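# Picard's theorem over $\mathbf Z$: exceptional values, deficiencies, rationality

Claude

*Autonomous unpublished manuscript*

## Introduction

An analytic space over $\mathbf Z$ in the sense of Berkovich has a complex part and a $p$-adic part for every prime $p$. The simplest functions on such spaces are Harbater's *convergent arithmetic power series* [Har], the series with integer coefficients that converge on a complex disc. Their behaviour depends sharply on the radius $r$ of that disc.

For $r<1$, they are plentiful. Lemanissier and Poineau [LP, Chapter 8] prove Theorems A and B for closed polydiscs over $\mathbf Z$, and deduce that the corresponding rings of series are noetherian. There is no Picard theorem at these radii: all the series $\sum\pm q^n$ are bounded on $|q|\le r$. For $r>1$, an integer series that is meromorphic on $|q|<r$ is rational. This is Borel's theorem [Bo], which Dwork [Dw] extended to several places.

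The remaining case is the open unit disc over $\mathbf Z$. Its functions include modular forms with integer coefficients and the generating series of every set of natural numbers. Nevertheless it resembles the complex plane. It satisfies Liouville's theorem, since a bounded integer series is a polynomial by Parseval's formula. Salem [Sa] proved in 1945 that it satisfies the Casorati–Weierstrass theorem. Cantor [Can] proved in 1963 that an integer series of bounded Nevanlinna characteristic is rational, so that the values omitted by a non-rational series form a set of capacity zero.

Complex analysis alone goes no further. Every closed set of capacity zero with at least three points is omitted by a function of unbounded characteristic, namely the universal covering of its complement [Ne]. To our knowledge, it was not known whether the values omitted by a non-rational integer series are finite, or even countable, in number.

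### 0.1. Aims

We show that the two main theorems of value distribution theory hold on the unit disc over $\mathbf Z$, with larger constants and with no growth hypothesis. Call a value *exceptional* if it is taken only finitely many times.

**Theorem 5.2.** *Let $f\in\mathbf Z[[q]]$ be the Taylor series of a function meromorphic on the complex unit disc. Suppose that $f$ is not rational.*

1. *The function $f$ has at most $22$ exceptional values in $\mathbf P^1(\mathbf C)$.*
2. *Its Nevanlinna deficiencies satisfy $\sum_\alpha\delta(\alpha)\le C_0$, where $C_0$ is an absolute constant. If $f$ is a normal function, the sum is at most $160/7$.*

The values are arbitrary points of the sphere; they are not assumed algebraic. Picard's constant $2$ cannot be kept, because the Rogers–Ramanujan continued fraction has $12$ exceptional values (Example 5.3). The best constant in (1) therefore lies between $12$ and $22$. We do not determine it, and we make no attempt to optimize $C_0$.

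### 0.2. Organization of the text

**Section 1: Preliminaries and reminders.** We fix notation and recall the properties of the Hankel determinants $H_n(f)$. Following Pólya [Pól] and Cantor, we will prove rationality by showing that these integers tend to zero.

**Section 2: Two tools from potential theory.** We bound $H_n(f)$ in terms of a contour and a test function. We then study the curves that will serve as contours.

**Section 3: Study of normal functions.** This section contains the main estimate.

**Theorem 3.2.** *Let $f$ be a non-constant normal function on the unit disc, holomorphic at $0$. Let $E\subset\mathbf P^1(\mathbf C)$ be finite, let $0<\kappa<7/80$, and put $r_n=e^{-1/n}$. Then*
$$\frac1n\log|H_n(f)|\le 2\,T(r_n)-\kappa\sum_{\alpha\in E}m(r_n,\alpha)+O(1).$$

Bounds for Hankel determinants by the characteristic $T$ are classical; compare Pommerenke [Pom]. The negative term is the new point.

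The criteria of Carlson [Car] and Pólya, and the later ones of [BCL] and [CDT], need an analytic continuation to a region strictly larger than the critical one. Here there is no continuation. Instead, a deficient value $\alpha$ forces $f$ to differ from $\alpha$ by $O(|q|^{2n})$ along many small semicircles standing on the unit circle. A determinant of order $n$ behaves as if $f$ continued through them as the constant $\alpha$. Each exceptional value saves a fixed multiple of $T$, whereas the loss $2T$ occurs only once.

**Section 4: The general case.** We remove the normality hypothesis, at the cost of the explicit constant.

**Section 5: Convergent arithmetic power series.** We prove a Borel–Dwork criterion at the critical radius over any number field (Theorem 5.1), and deduce Theorem 5.2. We also treat the polydiscs of [LP].

**Theorem 5.4.** *A series in $\mathbf Z[[q_1,\dots,q_d]]$ that defines a holomorphic map from the unit polydisc to the complement of $23$ points of $\mathbf P^1(\mathbf C)$ is rational.*

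### 0.3. Applications

**Generating series.** Let $(a_n)$ be a sequence of integers with $\limsup|a_n|^{1/n}\le1$ that satisfies no linear recurrence with constant coefficients. Since $\infty$ is omitted, Theorem 5.2 shows that $\sum a_nq^n$ takes every complex value infinitely often, with at most $21$ exceptions. This applies to every sequence of signs that is not eventually periodic, to the Möbius function, and to the indicator function of the primes.

**Modular functions.** Suppose that a lattice in $\mathrm{PSL}_2(\mathbf R)$, arithmetic or not, has a modular function of degree $e\ge 1$ with integer Fourier coefficients at one cusp. Then it has at most $160e/7$ cusps (Corollary 5.5).

### 0.4. Prerequisites

The question comes from global analytic geometry, but the proofs take place in the archimedean fibres and reach the other fibres through the product formula. They use no result of [LP]. We assume Montel's theorem, basic Nevanlinna theory [Hay, Chapters 1 and 2], and elementary potential theory in the plane.

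## 1. Preliminaries and reminders

This section collects standard material on value distribution and on Hankel determinants.

### Value distribution

Let $\mathbf D=\{|q|<1\}$. We denote by $[a,b]\le 1$ the chordal distance $|a-b|/\sqrt{(1+|a|^2)(1+|b|^2)}$, and by $f^\#=|f'|/(1+|f|^2)$ the spherical derivative. For a non-constant meromorphic function $f$ on $\mathbf D$, set
$$T(r)=\frac1\pi\iint_{|q|<r}(f^\#)^2\log\frac r{|q|},\qquad m(r,a)=\frac1{2\pi}\int_0^{2\pi}\log\frac{1}{[f(re^{i\theta}),a]}\,d\theta .$$
Let $N(r,a)=\sum\log(r/|q|)$, summed with multiplicity over the solutions of $f(q)=a$ with $0<|q|<r$. The first main theorem states that
$$m(r,a)+N(r,a)=T(r)+\log\frac1{[f(0),a]}\qquad(a\ne f(0)).\tag{1.1}$$
For $a=f(0)$, the last term is replaced by one that is bounded as $r\to1$.

For a finite set $E$, write $m(r,E)=\sum_{\alpha\in E}m(r,\alpha)$. If $T$ is unbounded, set
$$\delta(\alpha)=\liminf_{r\to1}\frac{m(r,\alpha)}{T(r)},\qquad \operatorname{def}(f)=\sup_E\ \liminf_{r\to1}\frac{m(r,E)}{T(r)}\ \ge\ \sum_\alpha\delta(\alpha).$$
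An exceptional value has $\delta(\alpha)=1$. The second main theorem in the disc [Hay, Chapter 2] gives
$$\operatorname{def}(f)>2\ \Longrightarrow\ T(r)=O\Big(\log\frac1{1-r}\Big).\tag{1.2}$$

The function $f$ is *normal* if $\nu(f)=\sup(1-|q|)f^\#(q)$ is finite. In that case $T(r)=O(\log\frac1{1-r})$, with a constant depending only on $\nu(f)$.

**Lemma 1.1.** *A function with three exceptional values is normal. If the three values are omitted, then $\nu(f)$ is bounded in terms of them.*

*Proof.* The functions $t\mapsto f(q+(1-|q|)t)$ omit the three values on $\mathbf D$ when $|q|$ is close to $1$, and for all $q$ in the second case. By the theorems of Montel and Marty, their spherical derivatives at $0$ are bounded. ∎

### Hankel determinants

For a series $f=\sum a_mq^m$ over a field, set $H_n(f)=\det(a_{i+j+1})_{0\le i,j<n}$. We have $H_n(f(cq))=c^{n^2}H_n(f)$. By Kronecker's theorem, $f$ is rational if $H_n(f)=0$ for all large $n$.

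**Lemma 1.2.** *Let $f=g_0/g_1$ with $g_1(0)\ne0$, and write*
$$\frac{g_0(X)g_1(Y)-g_1(X)g_0(Y)}{X-Y}=\sum c_{ij}X^iY^j .$$
*Then $\det(c_{ij})_{0\le i,j<n}=g_1(0)^{2n}H_n(f)$. In particular, for $a\neq f(0)$,*
$$H_n\big(1/(f-a)\big)=(-1)^n(f(0)-a)^{-2n}H_n(f).$$

*Proof.* The series equals $g_1(X)g_1(Y)\sum a_{i+j+1}X^iY^j$. Multiplication by $g_1$ is triangular, with diagonal entries $g_1(0)$. For the last formula, use the pair $(1,f-a)$. ∎

**Lemma 1.3** (Cantor [Can]). *If $f$ is holomorphic at $0$ and $T$ is bounded, then $|H_n(f)|^{1/n}\to0$.*

*Proof.* Write $f=g_0/g_1$, with $g_0,g_1$ holomorphic and bounded by $1$, and $g_1(0)\ne0$. Let $g^{[i]}$ be obtained from $g$ by deleting the terms of degree at most $i$ and dividing by $q^{i+1}$. Then
$$\sum_jc_{ij}q^j=g_1g_0^{[i]}-g_0g_1^{[i]}.$$
The $H^2$-norm of this function tends to $0$ as $i\to\infty$. Apply Hadamard's inequality and Lemma 1.2. ∎

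## 2. Two tools from potential theory

We first bound $H_n(f)$ in terms of a contour and a test function (Proposition 2.2). We then describe the level curves from which the contours will be built (Lemma 2.3).

**Notation.** We work on the cylinder $\mathbf C/2\pi i\mathbf Z$, with coordinate $z=x+iy$, and write $x^\pm=\max(\pm x,0)$. The *axis* is the circle $x=0$, and $\langle\psi\rangle$ is the mean of $\psi$ on it. The map $z\mapsto e^{-z}$ identifies the half-cylinder $x>0$, completed by a point $\infty$, with $\mathbf D$. Curves going around the cylinder are oriented by increasing $y$.

**Definition.** The *gain* of a real Lipschitz function $\psi$ with compact support on the cylinder is
$$G(\psi)=2\langle\psi\rangle-\frac1{2\pi}\iint|\nabla\psi|^2 .$$

### An upper bound for Hankel determinants

The next lemma uses the familiar device of spreading point charges over small circles.

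**Lemma 2.1.** *Let $\psi$ be $\Lambda$-Lipschitz with compact support. Let $n\ge5$, and let $z_1,\dots,z_n$ have real parts $x_j\ge-1$. Then*
$$\prod_{j<l}|e^{z_j}-e^{z_l}|^2\le (Cn)^n\exp\Big(2n\sum_j\big(x_j^++\psi(z_j)\big)-n^2G(\psi)\Big),$$
*where $C$ depends only on $\Lambda$.*

*Proof.* We work in the plane of $w=e^z$, and write $I(\mu)=\iint\log|w-w'|\,d\mu\,d\mu$. Let $\sigma$ be the uniform probability measure on $|w|=1$. Let $\mu_j$ be the one on $|w-e^{z_j}|=1/n$, and put $\mu=\frac1n\sum\mu_j$. By subharmonicity of the logarithm, and since $I(\mu_j)=-\log n$,
$$\sum_{j\ne l}\log|e^{z_j}-e^{z_l}|\le n^2I(\mu)+n\log n .$$

Let $V(w)=\int\log|w-w'|\,d(\mu-\sigma)(w')$. Green's formula gives
$$-I(\mu-\sigma)=\frac1{2\pi}\iint|\nabla V|^2,\qquad \int\psi\,d(\sigma-\mu)=\frac1{2\pi}\iint\nabla\psi\cdot\nabla V .$$
Moreover $I(\mu)=I(\mu-\sigma)+2\int x^+d\mu$. The inequality $\iint|\nabla(V-\psi)|^2\ge0$ therefore reads
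$$I(\mu)\le2\int(x^++\psi)\,d\mu-G(\psi).$$
Finally, on the support of $\mu_j$, the function $x^++\psi$ differs from its value at $z_j$ by $O_\Lambda(1/n)$. ∎

Let $f$ be non-constant, meromorphic on $\mathbf D$ and holomorphic at $0$. Consider the following data:

- a closed disc $U\subset\mathbf C$ not containing $f(0)$;
- an integer $n\ge5$ and a radius $r\in[e^{-1/n},1)$;
- a piecewise smooth curve $\Gamma$ of length at most $4\pi$, which is a graph over the axis and lies in $0\le x\le1$;
- a $\Lambda$-Lipschitz function $\psi$ with compact support, such that $\psi\le0$ to the right of $\Gamma$.

Put $F(z)=f(re^{-z})$ and $g_a=1/(F-a)$.

**Proposition 2.2.** *Suppose that a number $B\ge1$ satisfies the following two conditions.*

1. *We have $\iint_{\{x\ge0,\ F\in U\}}|F'|^{3/2}\le(Bn)^{1/2}$.*
2. *For every $a\in U\setminus F(\Gamma)$, there is a complex measure $\mu_a$ on $\{|x|\le1\}$ such that*
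$$\int_\Gamma g_a\,e^{mz}dz=\int e^{mz}d\mu_a\quad(m\ge1),\qquad \int e^{2n(x^++\psi)}d|\mu_a|\le B\int_\Gamma(1+|g_a|)\,|dz| .$$

*Then*
$$\frac1n\log|H_n(f)|\le\Big(2+\frac1n\Big)T(r)-nG(\psi)+\log B+C,$$
*where $C$ depends only on $U$, $f(0)$ and $\Lambda$.*

*Proof.* We first choose $a$. The area integral of $1/|w-a|$ over $a\in U$ is bounded independently of $w$. By the area formula, the integral over $U$ of
$$\sum_{F(\zeta)=a,\ \operatorname{Re}\zeta\ge0}|F'(\zeta)|^{-1/2}$$
is the left side of (1). So there is a regular value $a\in U\setminus F(\Gamma)$ of $F$ such that
$$\int_\Gamma(1+|g_a|)\,|dz|\le C,\qquad\sum_{\zeta\in Z}|F'(\zeta)|^{-1/2}\le C(Bn)^{1/2}.$$
Here $Z$ is the finite set of poles of $g_a$ to the right of $\Gamma$, and we take $C\ge1$. By (1.1),
$$\sum_{\zeta\in Z}\operatorname{Re}\zeta\le N(r,a)\le T(r)+C.$$

Write $g_a=\sum b_me^{-mz}$ near $\infty$, and put $D=\det(b_{i+j+1})_{0\le i,j<n}$. Lemma 1.2 and the inequality $r^{n^2}\ge e^{-n}$ give $|H_n(f)|\le C^n|D|$. By the residue theorem, $b_m=\int e^{mz}d\mu$ for $m\ge1$, where
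$$\mu=\frac{\mu_a}{2\pi i}+\sum_{\zeta\in Z}\frac{\delta_\zeta}{F'(\zeta)} .$$
Heine's formula then gives
$$D=\frac1{n!}\int\prod_{j<l}(e^{z_j}-e^{z_l})^2\prod_je^{z_j}d\mu(z_j).$$

The integrand vanishes when two variables lie at the same point of $Z$. We expand according to the subset $P\subset Z$ of occupied points and apply Lemma 2.1. Since $\psi\le0$ on $Z$, we obtain
$$|D|\le (Cn)^n\,e^{(2n+1)T(r)-n^2G(\psi)}\sum_{P\subset Z,\ |P|\le n}\frac{B^{\,n-|P|}}{(n-|P|)!}\prod_{\zeta\in P}\frac1{|F'(\zeta)|}.$$
As $n^{n-|P|}/(n-|P|)!\le e^n$, this is at most
$$(CB)^n\,e^{(2n+1)T(r)-n^2G(\psi)}\prod_{\zeta\in Z}\Big(1+\frac n{B|F'(\zeta)|}\Big).$$
The last product is at most $e^{Cn}$, because $\log(1+t)\le t^{1/2}$. ∎

### Level curves of a positive harmonic function

Let $\varphi\ge1$ be a continuous function on the axis, with mean $M$. Let $h$ be its Poisson integral on $x>0$. Viewing $\varphi$ as a periodic function on $\mathbf R$, we have
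$$\frac{h(z)}x=\frac1\pi\int_{\mathbf R}\frac{\varphi(t)\,dt}{|z-it|^2}.$$
For fixed $y$, this has negative derivative in $x$ and decreases from $\infty$ to $0$. For $s>0$, we therefore have
$$\{x>0,\ h>sx\}=\{0<x<\beta_s(y)\}$$
for a smooth positive periodic function $\beta_s$. Harnack's inequality gives $h(1+iy)\le3M$, so $\beta_s\le1$ when $s\ge3M$.

These curves, and the map $\Theta$ in the next proof, appear in Biane's study of free convolution [Bi].

**Lemma 2.3.** *Let $s>0$.*

1. *Every point $z_0=\beta_s(y_0)+iy_0$ lies on a circle $|z-ic|=\rho$, with $c$ real, such that*
$$\beta_{s/R^2}(y)^2\ge R^2\rho^2-(y-c)^2\qquad\text{for all }R\ge1\text{ and }y\in\mathbf R .$$
2. *The graph of $\beta_s$ has length at most $4\pi$ on the cylinder.*
3. *The mean of $\beta_s$ is at least $M/2s$.*

*Proof.* (1) The function
$$z\mapsto\frac1\pi\int\frac{|z-it|^2}{|z_0-it|^4}\,\varphi(t)\,dt$$
has the form $b(|z-ic|^2+\tau^2)$, with $b>0$ and $c,\tau$ real. Its value at $z_0$ is $s$. Put $\rho=|z_0-ic|$. The Cauchy–Schwarz inequality gives
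$$s^2\le\frac{h(z)}x\cdot s\,\frac{|z-ic|^2+\tau^2}{\rho^2+\tau^2}.$$
Hence $h/x>s/R^2$ when $x>0$ and $|z-ic|<R\rho$.

(2) Write $\beta=\beta_s$. For $R=1$, the inequality in (1) is an equality at $y_0$. Therefore $(\beta^2)''\ge-2$ everywhere. With $\theta=\arctan\beta'$, this says that $\beta\theta'\ge-1$. It follows that
$$0=\int_0^{2\pi}(\beta\sin\theta)'\,dy\ge\int_0^{2\pi}\Big(\frac1{\cos\theta}-2\cos\theta\Big)dy .$$
The length $\int dy/\cos\theta$ is thus at most $4\pi$.

(3) Let $\Phi$ be holomorphic on $\{x>0\}\cup\{\infty\}$ with real part $h$, and put $\Theta=z-\Phi/s$. We have
$$|\Phi'(z)|=\frac1\pi\Big|\int\frac{\varphi(t)\,dt}{(z-it)^2}\Big|<\frac{h(z)}x .$$
On the graph $\Gamma$ of $\beta$, this gives $|\Theta'-1|<1$, hence $\operatorname{Re}(1/\Theta')>1/2$.

On $\Gamma$, we also have $\Theta=i\eta(y)$ with $\eta$ real. Differentiating gives $\eta'/\Theta'=1-i\beta'$, so $0<\eta'<2$. By Cauchy's theorem, $\int_\Gamma\Phi\,d\Theta=\int_\Gamma\Phi\,dz=2\pi i\,\Phi(\infty)$. Taking imaginary parts,
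$$2\pi M=\int_0^{2\pi}s\beta\,\eta'\,dy\le2s\int_0^{2\pi}\beta\,dy .\qquad∎$$

For each $y_0$ modulo $2\pi$, we fix one pair $(c,\rho)$ as in (1). We call these the *supporting pairs* of $\beta_s$.

## 3. Study of normal functions

We construct a test function for a single half-disc, and then take the upper envelope of its copies over the supporting pairs. Put
$$\Omega=\{x<0\}\cup\{|z|<1\}\subset\mathbf C .$$

**Lemma 3.1.** *There is a Lipschitz function $\chi_0\ge0$ on $\mathbf C$, with compact support in $\Omega$, such that $x^++\chi_0$ is subharmonic and*
$$\chi_0(iy)\ge\tfrac25\sqrt{\tfrac78-y^2}\qquad\text{for }y^2\le\tfrac78 .$$

*Proof.* The map $w=(i-z)/(i+z)$ sends $\Omega$ onto the sector $-\pi<\arg w<\pi/2$. Hence
$$\xi=|w|^{2/3}e^{2i(\pi+\arg w)/3}$$
maps $\Omega$ onto the upper half-plane, and sends $\infty$ to $1$. Set $v=\frac43\operatorname{Im}\frac1{1-\xi}$ on $\Omega$, and $v=0$ elsewhere. This function is continuous and subharmonic on $\mathbf C$.

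Near $\infty$ in $\Omega$, we have $\frac43(1-\xi)^{-1}=-iz+c_0+O(1/z)$. The constant $c_0$ is real, because $v$ vanishes on $\partial\Omega$. Thus $v-x^-\to0$ at infinity.

Let $y=\tanh\sigma$ and $t=\cosh(2\sigma/3)\ge1$. Then $\xi(iy)=e^{-4\sigma/3+2\pi i/3}$, and
$$v(iy)=\frac2{\sqrt3\,(4t^2-1)},\qquad 1-y^2=\frac2{(t+1)(2t-1)^2}.$$
The inequality $v(iy)^2>\frac4{25}(\frac78-y^2)$ is therefore equivalent to
$$200(t+1)+3(t+1)(4t^2-1)^2-48(2t+1)^2>0 .$$
With $t=1+u$ and $u\ge0$, the left side is at least $22-61u+336u^2$, which is positive.

By compactness, there is $\varepsilon_0>0$ such that $v(iy)-\varepsilon_0\ge\frac25\sqrt{7/8-y^2}$ for $y^2\le7/8$. Take $\chi_0=(v-x^--\varepsilon_0)^+$. Its support is a compact subset of $\Omega$, where $v$ is smooth, so it is Lipschitz. Finally, $x^++\chi_0=\max(x+v-\varepsilon_0,\,x^+)$ is subharmonic. ∎

Fix $R\ge2$ such that $\chi_0$ is supported in $|z|<R-1$.

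**Theorem 3.2.** *Let $f$ be a non-constant normal function on $\mathbf D$, holomorphic at $0$. Let $E\subset\mathbf P^1(\mathbf C)$ be finite, let $0<\kappa<7/80$, and put $r_n=e^{-1/n}$. There are $C$ and $n_0$ such that*
$$\frac1n\log|H_n(f)|\le2\,T(r_n)-\kappa\,m(r_n,E)+C\qquad(n\ge n_0).$$
*If $f(0)\notin E$, then $C$ and $n_0$ depend only on $\kappa$, $E$, $f(0)$ and an upper bound for $\nu(f)$.*

*Proof.* Put $k=|E|$, and define $L>2$ by $\kappa=7/(40L)$. Fix a closed disc $U\subset\mathbf C$ disjoint from $E\cup\{f(0)\}$. Fix $\varepsilon>0$ such that the closed chordal discs of radius $2\varepsilon$ around the points of $E$ are disjoint from each other and from $U$.

Set $F(z)=f(r_ne^{-z})$. No constant below depends on $n$. Normality gives
$$F^\#(z)\le\frac{\nu(f)}{x+1/n}.\tag{3.1}$$
In particular, condition (1) of Proposition 2.2 holds with $B=O(1)$.

*Step 1. A harmonic lower bound for the proximity to $E$.* Put
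$$p=\sum_{\alpha\in E}\log\frac1{[F,\alpha]}\ge0.$$
We have $\Delta p\le2k(F^\#)^2$ in the sense of distributions, while $\Delta\log(1+nx)=-(x+1/n)^{-2}$. By (3.1), the function $p+C_1\log(1+nx)$ is superharmonic for $C_1=2k\,\nu(f)^2$.

On the axis, let $\varphi=1+\min(p,N)$. We take $N$ so large that its mean $M$ satisfies
$$m(r_n,E)\le M\le m(r_n,E)+1.$$
Let $h$ be the Poisson integral of $\varphi$. It is bounded, so the minimum principle gives
$$p\ge h-1-C_1\log(1+nx)\qquad(x\ge0).\tag{3.2}$$

Put $\beta=\beta_{Ln}$ and $\gamma=\beta_{Ln/R^2}$. Since $M=O(\log n)$, we have $\beta\le\gamma\le1$ for large $n$. Let $\Gamma$ be the curve $x=\beta(y)$, and let $\Gamma'$ be the curve $x=-\gamma(y)$. Both have length at most $4\pi$.

Choose a constant $A\ge1$ such that
$$Lt/R^2-1-C_1\log(1+t)>k\log(1/\varepsilon)\qquad\text{for all }t\ge A,$$
and define
$$Y=\{y:\gamma(y)\le A/n\},\qquad W=\{z:\ y\notin Y,\ -\gamma(y)<x<\beta(y)\}.$$

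*Step 2. Moving the constants across $W$.* For $\alpha\in E$, fix a smooth function $\pi_\alpha$ on the sphere that equals $1$ within distance $\varepsilon$ of $\alpha$ and $0$ beyond distance $2\varepsilon$. For $a\in U\setminus F(\Gamma)$, put
$$\lambda(y)=\sum_{\alpha\in E}\frac{\pi_\alpha(F(A/n+iy))}{\alpha-a},$$
with the convention $1/\infty=0$. Then $|\lambda|\le C$, and $|\lambda'|\le Cn$ by (3.1).

Let $y\notin Y$. On the segment $A/n\le x\le\gamma(y)$, we have $h\ge Lnx/R^2$, so $p>k\log(1/\varepsilon)$ by (3.2). Along this segment, $F$ therefore stays within distance $\varepsilon$ of a single point $\alpha\in E$. It follows that $\lambda(y)=1/(\alpha-a)$, and that $\lambda'=0$ outside $Y$.

Suppose that $\beta(y)>A/n$. Then $y\notin Y$, and the point $z=\beta(y)+iy$ lies on the above segment. At this point $h=Lnx$. As $L>2$, inequality (3.2) gives
$$\log\frac1{[F(z),\alpha]}\ge p(z)-k\log\frac1\varepsilon\ge2nx-C,$$
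so $|g_a-\lambda|\le Ce^{-2nx}$ at $z$. At the other points of $\Gamma$, we have $nx\le A$. In both cases,
$$|g_a-\lambda|\,e^{2nx}\le C(1+|g_a|)\quad\text{on }\Gamma.\tag{3.3}$$

Stokes' formula on the strip $\Sigma$ between $\Gamma'$ and $\Gamma$ gives
$$\int_\Gamma g_ae^{mz}dz=\int_\Gamma(g_a-\lambda)e^{mz}dz+\int_{\Gamma'}\lambda e^{mz}dz-\iint_\Sigma\lambda'e^{mz}\,dx\,dy .$$
The right side defines a measure $\mu_a$ carried by the complement of $W$. The last integrand vanishes unless $y\in Y$, and there $\Sigma$ lies in $|x|\le A/n$. Together with (3.3) and the bound $|\lambda'|\le Cn$, this shows that
$$\int e^{2nx^+}d|\mu_a|\le C\int_\Gamma(1+|g_a|)\,|dz| .$$
Hence condition (2) of Proposition 2.2 holds with $B=O(1)$, for every $\psi$ that vanishes outside $W$.

*Step 3. The test function.* Define
$$\psi(z)=\sup\ \rho\,\chi_0\Big(\frac{z-ic}\rho\Big),$$
where the supremum is over the supporting pairs $(c,\rho)$ of $\beta$ with $\rho\ge A/n$. If there are none, put $\psi=0$. We have $R\rho\le\gamma(c)\le1$, so each term is well defined on the cylinder. The function $\psi$ has the same Lipschitz bound as $\chi_0$, and $x^++\psi$ is subharmonic.

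We check that $\psi$ vanishes outside $W$. Suppose that the term indexed by $(c,\rho)$ is non-zero at $z$. Then $|z-ic|<(R-1)\rho$, and Lemma 2.3(1) gives
$$\gamma(y)>\max(\rho,|x|).$$
In particular, $y\notin Y$. If $x\ge0$, then also $|z-ic|<\rho$, so $x<\beta(y)$. Thus $z\in W$.

Since $\psi\ge0$ and $-\Delta\psi\le\Delta x^+$, we have
$$\iint|\nabla\psi|^2\le\int\psi\,\Delta x^+=2\pi\langle\psi\rangle .$$
Therefore $G(\psi)\ge\langle\psi\rangle$.

*Step 4. The mean of $\psi$.* Let $\theta=\sqrt{7/8}$ and $t\ge A/n$. The set $\{\beta>t\}$ is covered by the intervals $|y-c|<\sqrt{\rho^2-t^2}$ attached to the supporting pairs with $\rho>t$. Shrink each of these intervals about its centre by the factor $\theta$. By Lemma 3.1, we have $\psi(iy)>\frac25\theta t$ on the shrunken intervals.

Dilating the connected components of their union by $1/\theta$ covers the original intervals. Hence
$$\big|\{y:\psi(iy)>\tfrac25\theta t\}\big|\ge\theta\,\big|\{\beta>t\}\big| .$$
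We integrate over $t\ge A/n$ and use Lemma 2.3(3). Since $\frac25\theta^2=\frac7{20}$, we find
$$nG(\psi)\ge n\langle\psi\rangle\ge\frac7{20}\Big(\frac M{2L}-A\Big)\ge\kappa\,m(r_n,E)-A .$$
Proposition 2.2 now gives the result, because $T(r_n)/n$ is bounded.

The only estimate that uses more about $f$ than $f(0)$ and $\nu(f)$ is $M=O(\log n)$. When $f(0)\notin E$, it is uniform by (1.1). ∎

## 4. The general case

Without normality, inequality (3.2) is no longer available. We work instead with the spherical derivative, and discard the half-discs on which $f$ covers too much area.

**Theorem 4.1.** *There is an absolute constant $C_0$ with the following property. Let $f$ be meromorphic on $\mathbf D$, holomorphic at $0$ and of unbounded characteristic. If $\operatorname{def}(f)>C_0$, then $|H_n(f)|^{1/n}\to0$.*

*Proof.* Let $2<d<\operatorname{def}(f)$. Choose a finite set $E$ such that $m(r,E)\ge d\,T(r)$ for $r$ near $1$. We show that the conclusion holds once $d$ exceeds an absolute constant. The integer $n$ is large throughout. The constants $C$ may depend on $f$, $E$ and $d$, while $c_1,c_2>0$ are absolute.

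*Step 1. Choice of the radius.* By (1.2), the function $t\mapsto t\,T(e^{-t})$ attains its maximum on $(0,1/n]$. Let $t$ be a point where it does, and put $\tau=T(e^{-t})$. Then $\tau\to\infty$ with $n$, and
$$T(e^{-t/2})\le2\tau,\qquad t\ge\frac1{n\tau},\qquad\tau=O(\log n).$$
The last estimate follows from the second and (1.2).

Put $\varrho(a)=\prod_{\alpha\in E}[a,\alpha]^{-1}$. The number of solutions of $f=a$ in $|q|\le e^{-3t/4}$ is at most $(4/t)N(e^{-t/2},a)$. Integrating (1.1) against $\varrho$ on the sphere gives
$$\iint_{|q|\le e^{-3t/4}}(f^\#)^2\varrho(f)\le C\tau/t .$$
So there is $r\in[e^{-t},e^{-3t/4}]$ such that $F(z)=f(re^{-z})$ satisfies
$$\big\langle(F^\#)^2\varrho(F)\big\rangle\le C\tau/t^2\le Cn^2\tau^3 .$$
Note that $\tau\le T(r)\le2\tau$.

By concavity of the logarithm, the function $\ell=\log^+\big((F^\#)^2\varrho(F)/n^2\big)$ has mean $O(\log\tau)$. We have
$$2\log^+\frac{F^\#}n\le\ell,\qquad\log\varrho(F)\le\ell+2\log^+\frac n{F^\#}.$$
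Since $\langle\log\varrho(F)\rangle=m(r,E)\ge d\tau$, it follows that
$$\Big\langle\log^+\frac{F^\#}n\Big\rangle=O(\log\tau),\qquad\Big\langle\log^+\frac n{F^\#}\Big\rangle>\frac{d\tau}3 .$$

For any fixed disc $U\subset\mathbf C$, Hölder's inequality gives
$$\iint_{\{x\ge0,\,F\in U\}}|F'|^{3/2}\le C\Big(\iint_{x\ge0}\big(x+\tfrac t4\big)(F^\#)^2\Big)^{3/4}\Big(\iint_{x\ge0}\big(x+\tfrac t4\big)^{-3}\Big)^{1/4}\le C\tau^{3/4}t^{-1/2}.$$
Thus condition (1) of Proposition 2.2 holds with $B=C\tau^{5/2}$.

*Step 2. An upper bound for $F^\#$.* On the axis, put $\varphi=1+\min(\log^+(n/F^\#),N)$, where $N$ is chosen so that $\langle\varphi\rangle=d\tau/3$. Let $h$ be the Poisson integral of $\varphi$, and let $h_1$ be that of $\log^+(F^\#/n)$.

Let $Q$ be the Green potential on $\{x>0\}\cup\{\infty\}$ with $\Delta Q=-2(F^\#)^2$, so that $Q(\infty)=T(r)$. The function $S=1+h_1+2Q$ is positive and superharmonic, and $S(\infty)\le5\tau$. The function $\log F^\#-2Q$ is subharmonic and bounded above. The maximum principle therefore gives
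$$F^\#\le n\,e^{S-h}\qquad(x\ge0).\tag{4.1}$$

The function $\omega=\min(S/n,x)$ is Lipschitz and superharmonic, and it vanishes on the axis. It is thus the Green potential of a positive measure $\vartheta$. Since $x$ is the Green function with pole at $\infty$,
$$\frac1{2\pi}\iint|\nabla\omega|^2=\int\omega\,d\vartheta\le\int x\,d\vartheta=\omega(\infty)\le\frac{5\tau}n .\tag{4.2}$$

*Step 3. Choice of semicircles.* Consider the supporting pairs of $\beta=\beta_{3n}$. Their radii lie between $\min\beta>0$ and $1$. By Vitali's lemma, there are finitely many of them, $(c_j,\rho_j)$, such that:

- the arcs $|y-c_j|\le2\rho_j$ are disjoint;
- for every supporting pair $(c,\rho)$, the arc $|y-c|\le2\rho$ meets one of these arcs with $\rho_j\ge\rho/2$.

For every $y$, there is then an index $j$ with $|y-c_j|\le8\rho_j$ and $\beta(y)\le2\rho_j$. Lemma 2.3(3) yields
$$32\sum\rho_j^2\ge\int_0^{2\pi}\beta\,dy\ge\frac{\pi d\tau}{9n}.$$

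Put $\eta=1/200$. Discard $j$ if the integral of $|\nabla\omega|^2$ over the half-disc $\{x>0,\ |z-ic_j|<\rho_j\}$ exceeds $\eta^2\rho_j^2/10$. By (4.2), this decreases $\sum\rho_j^2$ by at most $100\pi\tau/(\eta^2n)$.

For each remaining $j$, Fubini's theorem and the Cauchy–Schwarz inequality provide $\rho_j'\in[\rho_j/2,\rho_j]$ such that $\int|\nabla\omega|\,|dz|\le\eta\rho_j$ along the semicircle
$$\Gamma_j=\{x\ge0,\ |z-ic_j|=\rho_j'\}.$$
Hence $\omega\le\eta\rho_j$ on $\Gamma_j$.

At a point of $\Gamma_j$ with $x>\eta\rho_j$, we have $S\le nx$ and $h\ge3nx$. So $F^\#\le ne^{-2nx}$ there, by (4.1). Let $\alpha_j=F(ic_j+\rho_j')$. Integrating along $\Gamma_j$ towards its midpoint gives $[F(z),\alpha_j]\le2n\rho_je^{-2nx}$ at such a point. At the other points we use $[F,\alpha_j]\le1$. Altogether,
$$[F(z),\alpha_j]\,e^{2nx}\le Ce^{2\eta n\rho_j}\quad\text{on }\Gamma_j.\tag{4.3}$$

Fix two disjoint closed discs in $\mathbf C\setminus\{f(0)\}$, independently of $n$. There is $\varepsilon>0$ such that every point of the sphere is at distance at least $\varepsilon$ from one of them. For one of the two discs, which we call $U$, the indices with $[\alpha_j,U]\ge\varepsilon$ carry at least half of the remaining sum $\sum\rho_j^2$. We keep only these indices.

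*Step 4. Conclusion.* Let $\Gamma$ be the axis, with the diameter of each $\Gamma_j$ replaced by $\Gamma_j$. For $a\in U\setminus F(\Gamma)$, the numbers $\lambda_j=1/(\alpha_j-a)$ are bounded, and
$$|g_a-\lambda_j|\le C(1+|g_a|)\,[F,\alpha_j].$$
Define $\mu_a$ as the sum of:

- $g_a\,dz$ on the part of $\Gamma$ lying on the axis;
- $(g_a-\lambda_j)\,dz$ on each $\Gamma_j$;
- $\lambda_j\,dz$ on the mirror image of each $\Gamma_j$ in the axis.

By Cauchy's theorem, this measure has the moments required in Proposition 2.2.

Let $\psi_j$ be the piecewise linear function of $|z-ic_j|$ that takes the values $\rho_j'/\pi-\eta\rho_j$, $-\eta\rho_j$ and $0$ at the distances $0$, $\rho_j'$ and $2\rho_j$, and vanishes beyond. These functions have disjoint supports. Their sum $\psi$ is $1$-Lipschitz, and $\psi\le0$ outside the discs $|z-ic_j|<\rho_j'$. By (4.3), condition (2) of Proposition 2.2 holds with $B=O(1)$.

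Finally,
$$2\pi G(\psi_j)\ge\frac{\rho_j'^2}\pi-8\eta\rho_j^2-4\pi\eta^2\rho_j^2\ge\frac{\rho_j^2}{30}.$$
Step 3 therefore gives $nG(\psi)\ge(c_1d-c_2)\tau$. Proposition 2.2, with $B=C\tau^{5/2}$, yields
$$\frac1n\log|H_n(f)|\le(5+c_2-c_1d)\,\tau+O(\log\tau).$$
The right side tends to $-\infty$ if $d>(5+c_2)/c_1$. ∎

**Corollary 4.2.** *Let $f$ be meromorphic on $\mathbf D$ and holomorphic at $0$. Then $|H_n(f)|^{1/n}\to0$ in each of the following cases:*

1. *$T$ is bounded;*
2. *$f$ has at least $23$ exceptional values;*
3. *$T$ is unbounded, $f$ is normal and $\operatorname{def}(f)>160/7$;*
4. *$T$ is unbounded and $\operatorname{def}(f)>C_0$.*

*Proof.* Case (1) is Lemma 1.3, and case (4) is Theorem 4.1. Case (3) follows from Theorem 3.2, with $\kappa$ close to $7/80$. In case (2), either $T$ is bounded, or $f$ is normal by Lemma 1.1 and $\operatorname{def}(f)\ge23>160/7$. ∎

## 5. Convergent arithmetic power series

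We now combine the archimedean estimates with the other places. We treat one variable over a number field, then several variables, and finally maps to curves.

Let $K$ be a number field. For a place $v$, let $|\cdot|_v$ extend the usual absolute value of $\mathbf Q$, and let $d_v$ be the local degree.

**Theorem 5.1.** *Let $R_v$ be positive real numbers, almost all equal to $1$, with $\prod_vR_v^{d_v}\ge1$. Let $f\in K[[q]]$ satisfy the following conditions.*

1. *For almost all finite $v$, the coefficients of $f$ are $v$-integral.*
2. *For every finite $v$, the series $f$ is a quotient of two series over $\mathbf C_v$ that are bounded on $|q|_v<R_v$.*
3. *For every archimedean $v$, the series $f(R_vq)$ extends meromorphically to $\mathbf D$ and satisfies one of the conditions of Corollary 4.2.*

*Then $f$ is rational.*

When $\prod R_v^{d_v}>1$, meromorphy alone suffices, by the Borel–Dwork theorem. The content of Theorem 5.1 is the case of equality.

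*Proof.* Put $u_{n,v}=R_v^{n^2}|H_n(f)|_v$. Outside a finite set of places independent of $n$, we have $u_{n,v}\le1$.

At each remaining finite place, write $f=g_0/g_1$ as in (2). After cancelling a power of $q$, we may assume that $g_1(0)\ne0$. The coefficients in Lemma 1.2 satisfy $|c_{ij}|_v\le CR_v^{-(i+j+1)}$, so $u_{n,v}\le C^n$.

At archimedean places, Corollary 4.2 gives $u_{n,v}^{1/n}\to0$. Hence $\prod_v|H_n(f)|_v^{d_v}<1$ for large $n$. The product formula forces $H_n(f)=0$, and Kronecker's theorem applies. ∎

**Theorem 5.2.** *Let $f$ be a non-rational meromorphic function on $\mathbf D$. Suppose that its expansion at $0$ lies in $\mathbf Z[[q]]$, or more generally in the fraction field of this ring. Then $T$ is unbounded, and:*

1. *$f$ has at most $22$ exceptional values;*
2. *$\sum_\alpha\delta(\alpha)\le\operatorname{def}(f)\le C_0$, and $\operatorname{def}(f)\le160/7$ if $f$ is normal.*

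*Proof.* Replacing $f$ by $1/f$ if necessary, we may write $f=g_0/g_1$ with $g_0,g_1\in\mathbf Z[[q]]$ and $g_1(0)\ne0$. Conditions (1) and (2) of Theorem 5.1 hold for $K=\mathbf Q$, with all $R_v=1$. So $f$ satisfies none of the conditions of Corollary 4.2. ∎

In particular, the theorem applies to every non-rational quotient of two analytic functions on the open unit disc over $\mathbf Z$.

**Example 5.3.** With $q=e^{2\pi i\tau/5}$, the Rogers–Ramanujan continued fraction is
$$q\prod_{m\ge1}(1-q^{5m})^{\left(\frac m5\right)}\in\mathbf Z[[q]],$$
where the exponent is the Legendre symbol. It induces an isomorphism from the modular curve $X(5)$ onto $\mathbf P^1(\mathbf C)$, which sends the twelve cusps to the vertices of an icosahedron [Du]. None of these twelve values is taken on $0<|q|<1$, and every other value is taken infinitely often. So neither $22$ nor $160/7$ can be replaced by a number smaller than $12$.

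**Theorem 5.4.** *Let $f\in\mathbf Z[[q_1,\dots,q_d]]$ be the Taylor series of a holomorphic map $\mathbf D^d\to\mathbf P^1(\mathbf C)\setminus E$, where $|E|=23$. Then $f$ is rational.*

*Proof.* Write $f=\sum f_m$, with $f_m$ homogeneous of degree $m$. Put
$$P_n=\det(f_{i+j+1})_{0\le i,j<n}\in\mathbf Z[q_1,\dots,q_d].$$
For $t$ in the unit torus, $P_n(t)$ is the $n$-th Hankel determinant of the function $q\mapsto f(qt)$.

These functions omit $E$ and have the same value at $0$. By Lemma 1.1, they are uniformly normal. The non-constant ones satisfy $m(r,E)\ge23\,T(r)$, by (1.1). Theorem 3.2, with $\kappa=2/23$, shows that $\frac1n\log|P_n(t)|$ is bounded above for $n\ge n_0$, uniformly in $t$. By Corollary 4.2, it tends to $-\infty$ for each $t$.

By Fatou's lemma, the mean of $\log|P_n|$ over the torus is negative for large $n$. A non-zero integer polynomial has Mahler measure at least $1$, so $P_n=0$.

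Now regard $t=(t_1,\dots,t_d)$ as indeterminates. Kronecker's theorem over $\mathbf Q(t)$ gives polynomials $A\ne0$ and $B$ with $A(t,q)f(qt)=B(t,q)$. Give each $t_i$ weight $1$ and $q$ weight $-1$. Since $f(qt)$ has weight $0$, we may assume that $A$ and $B$ are homogeneous. Then $A(t,1)\ne0$ and $A(t,1)f(t)=B(t,1)$. ∎

**Corollary 5.5.** *Let $X$ be a compact Riemann surface, let $u$ be a meromorphic function of degree $e\ge1$ on $X$, and let $S\subset X$ be finite with $|S|>160e/7$. Let $\pi:\mathbf D\to X$ be holomorphic, with $\pi^{-1}(S)$ finite. If $f=u\circ\pi$ has its expansion in $\mathbf Z((q))$, then $f$ is rational.*

*In particular, consider a lattice in $\mathrm{PSL}_2(\mathbf R)$ with a cusp of width $1$ at infinity. If it has a modular function of degree $e\ge1$ with expansion in $\mathbf Z((e^{2\pi i\tau}))$, then it has at most $160e/7$ cusps.*

*Proof.* Suppose that $f$ is not rational. The Poincaré metric of $X\setminus S$ dominates a smooth metric on $X$. Applying the Schwarz lemma on the discs used in Lemma 1.1 shows that $f$ is normal.

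Put $E=u(S)$, and let $T_\pi(r,\cdot)$ be the characteristic of $\pi$ with respect to a divisor on $X$. The first main theorem gives $m(r,E)\ge T_\pi(r,S)-O(1)$.

For rational $\theta<|S|/e$, the divisor $S-\theta\,u^*(\infty)$ has positive degree, so its characteristic is bounded below. Thus $m(r,E)\ge\theta\,T(r)-O(1)$. It follows that $\operatorname{def}(f)\ge|S|/e>160/7$, contrary to Theorem 5.2.

For the last assertion, take for $X$ the compactified quotient of the upper half-plane, and for $S$ its set of cusps. A non-constant modular function takes almost every value infinitely often on $\mathbf D$, so it is not a rational function of $q$. ∎
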